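# Five-vertex Gibbs measures, domino shuffling, and universality of local statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The five-vertex model is the ensemble of nonintersecting lattice paths with weight $r$ per corner. It is free fermionic only at $r=1$. We determine its local statistics for every $r\ne1$ and every slope in the liquid phase. Level surfaces of stationary domino shuffling turn out to be five-vertex Gibbs measures, which expresses each local probability as a finite sum of determinants. We prove that the liquid phase contains no other ergodic Gibbs measures and that the torus measures converge, as conjectured in the work of Kenyon and Prause. This includes the ferroelectric regime $r<1$, where the model is not monotone. For $r>1$ we also show that these measures give the local statistics in arbitrary domains. A by-product is the bulk limit of Grothendieck random partitions with $\beta<0$.

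## 1. Introduction

### 1.1. Local statistics beyond free fermions

Three results describe the bulk of a random lozenge tiling. The limit shape minimizes an explicit surface tension [CKP01]. Each non-extreme slope carries a unique ergodic Gibbs measure [She05], whose correlations are explicit [KOS06]. These measures are the local limits in arbitrary domains [Agg23].

For the five-vertex model, de Gier, Kenyon, and Watson [dGKW21] obtained the first of these results by the Bethe ansatz. Kenyon and Prause [KP22, Section 2] list convergence of the torus measures as open, and state uniqueness of the ergodic Gibbs measures as a conjecture.

As for correlations, Kenyon [Ken] wrote certain five-vertex distributions as products of two determinants. Following his suggestion, Gavrilova and Petrov [GP23] proved that all such *tilted biorthogonal ensembles* are cross-sections of two-dimensional determinantal processes. They asked whether this leads to five-vertex asymptotics, and pointed out obstacles, among them complex weights and parameters constrained by the Bethe equations.

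We realize the *whole* five-vertex configuration as a cross-section of a process with nonnegative weights. No Bethe roots appear.

### 1.2. The five-vertex model

A *height function* is a map $h\colon\mathbb Z^2\to\mathbb Z$ which is nondecreasing in both coordinates and satisfies $h(x+e_1+e_2)\le h(x)+1$. Its level lines are disjoint lattice paths. They have a *corner* in the unit square based at $x$ if $h(x+e_1)=h(x+e_2)$ and $h(x+e_1+e_2)=h(x)+1$.

A random height function is *Gibbs* in a finite set if, given its values elsewhere, its law is proportional to $r^{\#\text{corners}}$. A *Gibbs measure* is a law on height functions modulo constants with this property in every finite set. The *slope* $(s,t)$ of a translation invariant measure is its mean gradient. A slope is *liquid* if
$$s,t>0,\qquad s+t<1,\qquad st<r^2(1-s)(1-t).\tag{1.1}$$
This is the region where the surface tension is strictly convex [dGKW21]. For $r>1$ it is the whole open triangle.

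Fix $r\neq1$ and a liquid slope. Define $\vartheta\in\bigl(0,\pi/(1-\min(s,t))\bigr)$ by
$$r^2=\frac{\sin s\vartheta\,\sin t\vartheta}{\sin(1-s)\vartheta\,\sin(1-t)\vartheta}.\tag{1.2}$$
Since $x\cot x$ decreases on $(0,\pi)$, the right side increases from $st/((1-s)(1-t))$ to $\infty$. It equals $1$ at $\vartheta=\pi$. So $\vartheta$ exists and is unique. Put $q=\min(r^2,r^{-2})$ and
$$(\theta_1,\theta_2,\theta_3,\theta_4)=\begin{cases}\bigl(s\vartheta,\ t\vartheta,\ \pi-\vartheta,\ (1-s-t)\vartheta\bigr),&r<1,\\ \bigl(\pi-(1-s)\vartheta,\ \pi-(1-t)\vartheta,\ \vartheta-\pi,\ (1-s-t)\vartheta\bigr),&r>1.\end{cases}\tag{1.3}$$
Ptolemy's identity $\sin(\theta_1+\theta_3)\sin(\theta_2+\theta_3)=\sin\theta_1\sin\theta_2+\sin\theta_3\sin\theta_4$ shows that (1.2) is equivalent to
$$\theta_k>0,\qquad \sum_k\theta_k=\pi,\qquad \frac{\sin\theta_1\sin\theta_2}{\sin\theta_3\sin\theta_4}=\frac q{1-q}.\tag{1.4}$$

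### 1.3. Gibbs measures

Take the ergodic domino tiling of the plane with edge weights $\sin\theta_k$, and run domino shuffling forward and backward in time. With a suitable linear normalization, a level set of the space-time height function is a stepped surface. Let $\mu_{s,t}$ be its law. The precise definition is (3.7).

**Theorem 1.1.** *The measure $\mu_{s,t}$ is a translation invariant five-vertex Gibbs measure of slope $(s,t)$. The probability of any local event is $\pi/\vartheta$ times a finite sum of terms $q^a(1-q)^b\,\mathbb P(\text{finite domino pattern})$, and each of the latter probabilities is a Kasteleyn determinant. For example, the density of corners equals*
$$\frac{2}{\pi\vartheta}\Bigl(\theta_1\theta_2+\frac q{1-q}\theta_3\theta_4+\pi\theta_3\mathbf 1_{r>1}\Bigr).\tag{1.5}$$

**Theorem 1.2.** *For every $r\ne1$ and every liquid slope, $\mu_{s,t}$ is the unique ergodic Gibbs measure of that slope. The five-vertex measures on the $N\times N$ torus with height changes $(\lfloor Ns\rfloor,\lfloor Nt\rfloor)$ converge to it.*

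We do not treat slopes outside (1.1). For the ferroelectric six-vertex model, the analogous slopes are the subject of [Agg22].

### 1.4. Local statistics in arbitrary domains

**Theorem 1.3.** *Let $(s,t)$ be liquid and let $R_N\to\infty$. Let $h_N$ be Gibbs in $[-R_N,R_N]^2$, with boundary values within $o(R_N)$ of $sx_1+tx_2+\mathrm{const}$ in probability.*

1. *If $r>1$, then $h_N-h_N(0)$ converges locally in law to $\mu_{s,t}$.*
2. *If $r<1$, then $h_N$ seen from a uniformly random point of the square converges locally in law to $\mu_{s,t}$.*

Consider the model in any sequence of domains of size $N$ in which it has a limit shape. Near a point where the limit shape is differentiable with liquid gradient, the hypothesis holds with $R_N=\varepsilon_NN$, provided $\varepsilon_N\to0$ slowly enough. Thus part 1 is the five-vertex analogue of the Cohn–Kenyon–Propp conjecture, which [Agg23] proves for $r=1$. For $r<1$ we obtain only the averaged statement.

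### 1.5. Related work

Recent exact results for the five-vertex model concern partition functions [dGKWZ26], boundary correlations [CMMOP26], and Gibbs measures in a quadrant [GK25]. Bulk asymptotics are known for small perturbations of dimer models [GMT20], and for the six-vertex model at zero slope in a range of weights [DKLM26]. For $r>1$ the model is monotone, so uniqueness in that case may also be accessible by the methods of [She05], [LT20]. Those methods do not apply for $r<1$.

Domino shuffling comes from [EKLP92], [Pro03]. Its outermost level is TASEP [JPS98], and its relation to interlacing particle dynamics is developed in [Nor10], [BF14]. The recursion (3.2) below is the push-block dynamics of [WW09]. What we add is that *every* level is a five-vertex model, and that five-vertex measures can be lifted back to shuffling processes.

### 1.6. Outline

Section 2 collects known results and strengthens the theorem of [Agg23]. Section 3 studies cross-sections of shuffling and proves Theorem 1.1. Sections 4 and 5 construct the lifts for $r>1$ and $r<1$. Section 6 completes the proofs and treats Grothendieck random partitions.

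## 2. Stepped surfaces

### 2.1. Three descriptions

Let $\Pi$ be a lattice with basis $\mathbf a_1,\mathbf a_2,\mathbf a_3$, called its *axes*, and put $\mathbf d=\mathbf a_1+\mathbf a_2+\mathbf a_3$. A *surface* is a function $\eta\colon\Pi\to\{0,1\}$ which is nonincreasing along each axis. A height function determines a surface and a *plane partition* $Y$ by
$$\eta(-i\mathbf a_1-j\mathbf a_2+y\mathbf a_3)=1\iff h(i+y,j+y)\ge y\iff Y(i,j)\ge y.\tag{2.1}$$
If $h$ has asymptotic slope $(s,t)$ with $s+t<1$, then $Y$ is finite and nondecreasing, with asymptotic slope $(A,B)=(s,t)/(1-s-t)$.

Put $Y^-(v)=\max(Y(v-e_1),Y(v-e_2))$ and $Y^+(v)=\min(Y(v+e_1),Y(v+e_2))$. Then
$$Y^+(v)+Y^-(v+e_1+e_2)=Y(v+e_1)+Y(v+e_2).\tag{2.2}$$
Hence the formal sums $\sum_v(Y-Y^-)(v)$ and $\sum_v(Y^+-Y)(v)$ change by the same amount under finite modifications. We denote both by $\mathcal E(Y)$.

A point $p$ is *flippable* if changing $\eta(p)$ gives another surface. Put $\alpha=\eta(p-\mathbf a_1+\mathbf a_2)$ and $\alpha'=\eta(p+\mathbf a_1-\mathbf a_2)$. Raising $\eta(p)$ from $0$ to $1$ changes $\mathcal E$ by $\alpha+\alpha'-1$, and the number of corners by twice as much.

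A random surface is *$\rho$-Gibbs at $p$* if, whenever $p$ is flippable, the conditional odds of $\eta(p)=1$ against $\eta(p)=0$ equal $\rho^{\alpha+\alpha'-1}$. Flips connect all surfaces with given boundary values. So the $\rho$-Gibbs property is the Gibbs property of $h$ with $r^2=\rho$, and also that of $Y$ with weight $\rho^{\mathcal E(Y)}$. Uniform lozenge tilings correspond to $\rho=1$.

A law on height functions modulo constants gives a $\sigma$-finite measure $\mathsf S$ on surfaces, by choosing the constant with counting measure. If $\mathbf w\neq0$ is a nonnegative integer combination of the axes, write
$$\mathsf S^{\mathbf w}=\mathsf S\bigl(\,\cdot\mid\eta(0)=1,\ \eta(\mathbf w)=0\bigr).$$
Then $\mathsf S^{\mathbf d}$ is the original law of $h-h(0)$. If that law is ergodic Gibbs with slope in the open triangle, then $\mathsf S$ is invariant and ergodic under $\Pi$. In that case $\mathsf S^{\mathbf a_3}$ is an ergodic Gibbs law of $Y-Y(0)$ with slope $(A,B)$, and it determines $\mathsf S$ up to a factor.

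### 2.2. Known results

**(V) Variational principle** ([CKP01], [dGKW21], [KP22, Section 2]; see [She05], [LT20] for the general theory). There is a continuous convex surface tension $\sigma_\rho(s,t)$, whose Hessian is positive definite at liquid slopes. It is the minimal specific free energy of a translation invariant measure of slope $(s,t)$. For slopes in the open triangle, it is also the free energy per site on the torus and in domains with asymptotically planar boundary values.

In plane partition coordinates the surface tension becomes $\tau_\rho(A,B)=(1+A+B)\sigma_\rho(s,t)$, which has the same convexity properties. Thus, for $A,B>0$, a $K\times LK$ rectangle with boundary values within $o(K)$ of a plane of slope $(A,B)$ has partition function $\exp(-\tau_\rho(A,B) LK^2+o(K^2))$.

For $\rho=1$, the configuration stays within $o(K)$ of that plane with high probability. Moreover, $-\pi\sigma_1=\Lambda(\pi s)+\Lambda(\pi t)+\Lambda(\pi(1-s-t))$, where $\Lambda(x)=-\int_0^x\log|2\sin u|\,du$.

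**(D1)** For lozenges and for dominoes, each non-extreme slope carries a unique ergodic Gibbs measure, and it is mixing [She05], [KOS06]. We write $\mathsf L$ for the $\sigma$-finite version of the lozenge measure.

**(D2)** The union of two independent samples of this lozenge measure consists of finite cycles, and the expected number of cycles around a given point is infinite [She05, Chapter 9], [KOS06, Section 4].

**(D3)** In a uniform tiling of a finite simply connected domain, the height at a point has a log-concave distribution [She05, Chapter 8].

**(D4)** Consider uniform lozenge height functions on hexagons of side $R\to\infty$, with boundary values within $o(R)$ of a plane of non-extreme slope. Around any deterministic points at distance $o(R)$ from the center, the tilings converge to the ergodic Gibbs measure of that slope [Agg23].

### 2.3. Lozenge tilings seen from a line

We need (D4) at a random location.

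**Proposition 2.1.** *Let $\eta_N$ be random surfaces which are $1$-Gibbs in the ball of radius $R_N\to\infty$ about $0$. Suppose that in this ball they lie, in probability, within $o(R_N)$ of a plane through $0$ of non-extreme slope. Let $\mathbf w$ be as in Section 2.1 and not parallel to $\mathbf d$. Let $k_N\mathbf w$ be the last point of $\mathbb Z\mathbf w$ in the ball at which $\eta_N=1$. Then $\eta_N(k_N\mathbf w+\cdot)$ converges in law to $\mathsf L^{\mathbf w}$.*

*Proof.* Let $F(p)=\max\{k:\eta_N(p+k\mathbf d)=1\}$ be the height function of the tiling. By conditioning on $F$ outside a hexagon of side $cR_N$, we may assume that we are in the setting of (D4). Move the origin along $\mathbb Z\mathbf w$ to a median of $k_N$. This is a shift by $o(R_N)$, after which $F(0)$ has a bounded median. Put $b^2=\operatorname{Var}F(0)$.

*Step 1: adding a constant to $F$.* Let $F'$ be an independent copy of $F$, and let $\mathcal N$ count the cycles around $0$ in the union of the two tilings. Given the union, the cycles can be swapped independently, as in [Ken97]. So $F(0)-F'(0)$ is a sum of $\mathcal N$ independent signs, and $2b^2=\mathbb E\mathcal N=O(R_N)$. By (D2), (D4), and Fatou's lemma, $b\to\infty$.

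By (D3), all point probabilities of $F(0)$ are $O(1/b)$. Chebyshev's inequality then gives, for fixed small $\varepsilon$,
$$\mathbb P(\mathcal N\le\varepsilon^3b^2)\le\mathbb P(|F(0)-F'(0)|\le\varepsilon b)+\varepsilon\le C\varepsilon+o(1).$$
Let $W$ be the disc of radius $b^{5/4}$. The cycles around $0$ are nested, so all but $O(b^{5/4})$ of them surround $W$. Swapping these adds a binomial constant to $F|_W$. Put $M=\lfloor\varepsilon^3b\rfloor$. It follows that the laws of $F|_W$ and $F|_W-m$ are within $C\varepsilon+o(1)$ in total variation, for all $0\le m\le M$.

*Step 2: averaging.* Let $g$ be a local function of a surface. Let $k(m)$ be the last $k$ with $F(k\mathbf w)\ge m$, and let $\Phi_m$ be the value of $g$ on the surface $\mathbf 1_{F\ge m}$ seen from $k(m)\mathbf w$. The sum $\psi_k=\sum_{m:\,k(m)=k}\Phi_m$ is a bounded local function of the tiling near $k\mathbf w$. Its mean under the ergodic measure is
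$$\bar g=\int g\,\mathbf 1_{\eta(0)=1,\ \eta(\mathbf w)=0}\,d\mathsf L.$$
Apply (D4) and mixing to long blocks of fixed length. For each fixed $L$, this shows that the partial sums of $\psi_k-\bar g$ over subintervals of $[-Lb,Lb]$ are uniformly $o(b)$ in probability.

Let $c_0>0$ be the value of $\bar g$ for $g\equiv1$. Since $F(0)/b$ is tight, the case $g\equiv1$ gives $k(m)=(F(0)-m)/c_0+o(b)$ for $0\le m\le M$. So with high probability $\Phi_0,\dots,\Phi_M$ are determined by $F|_W$, and $M^{-1}\sum_{m=1}^M\Phi_m\to\bar g/c_0$ in probability. By Step 1, $\mathbb E\Phi_0$ is within $O(\varepsilon)+o(1)$ of $\bar g/c_0=\int g\,d\mathsf L^{\mathbf w}$. ∎

## 3. Domino shuffling and its cross-sections

### 3.1. Forward and backward rules

Fix $q\in(0,1)$ and write $\mathbb N=\{0,1,\dots\}$. A *configuration* is a function $\eta\colon\mathbb Z^4\to\{0,1\}$ which is nondecreasing along $e_1,e_2$ and nonincreasing along $e_3,e_4$.

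**Definition 3.1.** A random configuration satisfies the *forward rule* at $p$ if, given its values outside $p+\mathbb N^4$,
$$\eta(p)=\begin{cases}\min(\eta(p-e_3),\eta(p-e_4))&\text{with probability }q,\\ \max(\eta(p-e_1),\eta(p-e_2))&\text{with probability }1-q.\end{cases}\tag{3.1}$$
It satisfies the *backward rule* at $p$ if the reflected configuration $1-\eta(-\,\cdot)$ satisfies the forward rule at $-p$. We use the same terms for $\sigma$-finite measures.

Suppose that $\eta(n,y)=\mathbf 1_{X(n)\ge y}$ for some $X\colon\mathbb Z^3\to\mathbb Z$. We say that $X$ satisfies the forward rule at $n$ if, given its values outside $n+\mathbb N^3$, the variable $X(n)$ has the law of
$$\min\bigl\{\max(X(n-e_1),X(n-e_2))+\omega_n,\ X(n-e_3)\bigr\},\qquad \mathbb P(\omega_n=k)=(1-q)q^k.\tag{3.2}$$
The probabilities in this rule and in its reflection are
$$\begin{aligned}\kappa(n)&=q^{X(n)-\max(X(n-e_1),X(n-e_2))}(1-q)^{\mathbf 1[X(n)<X(n-e_3)]},\\ \kappa^*(n)&=q^{\min(X(n+e_1),X(n+e_2))-X(n)}(1-q)^{\mathbf 1[X(n+e_3)<X(n)]}.\end{aligned}\tag{3.3}$$

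The rule for $X$ throughout a cone $n+\mathbb N^3$ is equivalent to the rule for $\eta$ at all points over that cone. Indeed, (3.1) prescribes the hazard rates of (3.2). Conversely, attach independent $q$-coins to the points over the cone, and realize $\omega_n$ as the run of successes just above the maximum in (3.2). Then (3.1) holds, and the coin at $p$ affects nothing outside $p+\mathbb N^4$.

If $X$ is defined modulo constants, we fix the constant at a site outside the cone in question.

### 3.2. Cross-sections are Gibbs

For $S\subset\{1,2,3,4\}$ let $\Pi_S=\{p:\sum_{k\in S}p_k=0\}$. A configuration restricts to a surface on each of the following hyperplanes.

| Hyperplane | Axes | $\rho$ |
|---|---|---|
| $\Pi_3$ | $-e_1,\ -e_2,\ e_4$ | $q$ |
| $\Pi_{13}$ | $e_3-e_1,\ -e_2,\ e_4$ | $1$ |
| $\Pi_{14}$ | $e_4-e_1,\ -e_2,\ e_3$ | $1$ |
| $\Pi_{123}$ | $e_3-e_1,\ e_3-e_2,\ e_4$ | $1/q$ |

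**Proposition 3.2.** *Let $p$ lie in one of these hyperplanes $\Pi_S$. Suppose the forward rule holds on $p+\mathbb N^4$ and the backward rule holds on $p-\mathbb N^4$. Then $\eta|_{\Pi_S}$ is $\rho$-Gibbs at $p$.*

*Proof.* Suppose $p$ is flippable in $\Pi_S$. By monotonicity,
$$\eta(p+e_k-e_l)=1,\qquad\eta(p-e_k+e_l)=0\qquad(k\in\{1,2\},\ l\in\{3,4\}).\tag{3.4}$$
Let $\alpha,\alpha'$ be the values of $\eta$ at $p\pm(e_1-e_2)$, and let $\gamma,\gamma'$ be its values at $p\pm(e_3-e_4)$.

Call a neighbor of $p$ *loose* if its value does not constrain $\eta(p)$. The loose value is $1$ at $p+e_1,p+e_2,p-e_3,p-e_4$, and $0$ at the other four neighbors. Compute the probability of the loose value by the forward rule at $p+e_k$, and by the backward rule at $p-e_k$. Under (3.4) it is positive for both values of $\eta(p)$. Its ratio for $\eta(p)=1$ to $\eta(p)=0$ is as follows.

| $k$ | $1$ | $2$ | $3$ | $4$ |
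|---|---|---|---|---|
| at $p+e_k$ | $q^{\alpha-1}$ | $q^{\alpha'-1}$ | $(1-q)^{\gamma}$ | $(1-q)^{\gamma'}$ |
| at $p-e_k$ | $q^{\alpha'}$ | $q^{\alpha}$ | $(1-q)^{\gamma'-1}$ | $(1-q)^{\gamma-1}$ |

Put $U=q^{\alpha+\alpha'-1}$ and $V=(1-q)^{\gamma+\gamma'-1}$. Suppose all eight neighbors are loose. By the forward rule, the odds at $p$ given everything else are $q/(1-q)$ times the product of the first row, that is, $UV$.

Let $\Sigma$ be the complement of the cones $p+e_k+\mathbb N^4$ and $p-e_k-\mathbb N^4$ with $k\in S$. It contains $\Pi_S$. Given $\eta|_\Sigma$, the future cones and the past cones are generated independently by the two rules. The neighbors $p\pm e_k$ with $k\notin S$ are loose by flippability. By Bayes' formula, the odds at $p$ given $\eta|_{\Sigma\setminus p}$ equal $UV$ divided by the entries of the columns $k\in S$. The four column products are $U,U,V,V$, so these odds are
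$$U^{1-|S\cap\{1,2\}|}\,V^{1-|S\cap\{3,4\}|}.$$
In the four cases this is $U$, $1$, $1$, and $U^{-1}$, as required. ∎

### 3.3. Stationary shuffling

Let $\mathbf u=(-1,-1,1,1)$, and call $|p|=\sum_kp_k$ the *time* of $p$. Encode a configuration by $F(p)=\max\{k:\eta(p+k\mathbf u)=1\}$, so that $F(p+\mathbf u)=F(p)-1$.

The points of $\mathbb Z^4/\mathbb Z\mathbf u$ at two consecutive times form a square grid, whose edges of type $k$ join $p$ to $p+e_k$. Each square is bounded by the steps $e_1,-e_3,e_2,-e_4$ in some order. Along these steps the increments of $F$ are nonnegative and add up to $1$. So the edges along which $F$ changes are dual to a perfect matching, that is, to a domino tiling. In these terms (3.1) is domino shuffling.

**Proposition 3.3.** *Let $\theta$ satisfy (1.4). There is a translation invariant $\sigma$-finite measure $\mathsf M_\theta$ which satisfies both rules everywhere. Under it, any two consecutive times form the ergodic domino tiling with weights $\sin\theta_k$, and almost surely*
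$$F(p)=\frac1\pi(\theta_1p_1+\theta_2p_2-\theta_3p_3-\theta_4p_4)+o(\|p\|).\tag{3.5}$$

*Proof.* Stationarity of shuffling is known, see [CT21]. We include the short argument.

Sample times $0$ and $1$ from the ergodic domino measure with weights $\sin\theta_k$. An edge of type $k$ has probability $\theta_k/\pi$ [CKP01]. By (1.4), the Gibbs property says that time $1$ given time $0$ follows the forward rule, and time $0$ given time $1$ follows the backward rule.

Now sample time $2$ by the forward rule. Let $|p|=1$, and suppose all the points $p+e_k$ are loose, so that (3.4) holds. The odds at $p$ given the rest of time $1$ are $q/(1-q)$ divided by the product of the second row of the table. Conditioning also on time $2$ multiplies them by the product of the first row. The result is $(1-q)/q$, as the backward rule requires.

So the tiling formed by times $1$ and $2$ is Gibbs. It is ergodic, and its slope is determined by time $1$. By (D1) it has the same law as the initial tiling. Extend the chain to all times, and choose $F(0)$ with counting measure. The gradient of $F$ is a factor of the initial tiling and independent coins, so it is ergodic. This gives (3.5). ∎

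### 3.4. Proof of Theorem 1.1

Take $\Pi=\Pi_3$ if $r<1$, and $\Pi=\Pi_{123}$ if $r>1$. The sum of the axes of $\Pi$ is
$$\mathbf w=(-1,-1,0,1)\quad\text{or}\quad\mathbf w=(-1,-1,2,1),\quad\text{respectively.}\tag{3.6}$$
Define
$$\mu_{s,t}=\text{the law of the height function of }\eta|_\Pi\text{ under }\mathsf M_\theta^{\mathbf w}.\tag{3.7}$$
This law is translation invariant, and it is Gibbs by Proposition 3.2. By (3.5) and (1.3) its asymptotic slope is almost surely $(s,t)$.

The conditioning event $F(0)\ge0>F(\mathbf w)$ has mass $\mathbb E[F(0)-F(\mathbf w)]=\vartheta/\pi$, and it forces $F(0)\in\{0,1\}$. A local event involves $F$ at finitely many points. The differences of these values are determined by finitely many dominoes at an earlier time and finitely many coins. This gives the finite sum.

Corners of the two orientations alternate along paths, so they have equal densities. One orientation corresponds to the event $\eta(p)=1$, $\eta(p+\mathbf a_1)=\eta(p+\mathbf a_2)=0$. For $\Pi_3$, the mass of this event is the probability that a given face carries the dimers of types $1$ and $2$. That probability is the $2\times2$ Kasteleyn determinant $\pi^{-2}(\theta_1\theta_2+\frac q{1-q}\theta_3\theta_4)$.

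For $\Pi_{123}$, the mass is the probability that $F(p-e_3)>\max(F(p-e_1),F(p-e_2))$. This happens when the face $p$ carries either the same pair of dimers or its dimer of type $3$. Formula (1.5) follows. ∎

### 3.5. Rigidity

**Proposition 3.4.** *Let $\Pi$ be $\Pi_{13}$ or $\Pi_{14}$, and let $\mathbf w\in\Pi$ be as in Proposition 2.1. Let $B_N\subset\mathbb Z^4$ be balls about $0$ of radii $R_N\to\infty$. Suppose $\eta_N$ satisfies the forward rule on $B_N+\mathbb N^4$ and the backward rule on $B_N-\mathbb N^4$. Suppose also that in $B_N$ the surface $\eta_N|_\Pi$ lies, in probability, within $o(R_N)$ of the plane $\theta_1p_1+\theta_2p_2=\theta_3p_3+\theta_4p_4$, where $\theta$ satisfies (1.4). Then $\eta_N(k_N\mathbf w+\cdot)$ converges in law to $\mathsf M_\theta^{\mathbf w}$.*

*Proof.* The rules are symmetric in $e_3$ and $e_4$, so take $\Pi=\Pi_{13}$. Consider a subsequential limit $\eta$. Under $\mathsf M_\theta$ the section by $\Pi$ has law $\mathsf L$, by Proposition 3.2, (3.5), and (D1). Propositions 3.2 and 2.1 therefore show that $\eta|_\Pi$ has the required law.

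Since $k_N$ is determined by $\eta_N|_\Pi$, the limit satisfies the forward rule where $p_1+p_3>0$ and the backward rule where $p_1+p_3<0$. So does $\mathsf M_\theta^{\mathbf w}$. It remains to show that these properties determine the law.

Under $\mathsf L$, adjacent rows $Y(k-1,\cdot)$ and $Y(k,\cdot)$ of the plane partition touch at arbitrarily large positive and negative positions. Indeed, by stationarity the only alternative is that they never touch. A finite modification would then produce a nonempty finite set of contacts. By the Gibbs property this would have positive mass, contradicting stationarity.

Suppose the law has been determined on the slab $|p_1+p_3|\le \ell$. At a point of level $\ell+1$, monotonicity determines $\eta(p)$ unless $\eta(p-e_1)<\eta(p-e_3)$. The remaining points correspond to the cells between adjacent rows of the section at level $\ell$. By the previous paragraph they form finite clusters under the steps $\pm e_2,\pm e_4$. Applying (3.1) to finitely many clusters, in order of increasing time, determines their joint conditional law. Level $-\ell-1$ is treated in the same way, and induction finishes the proof. ∎

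**Corollary 3.5.** *Let $X$, defined modulo constants, satisfy both rules everywhere. Suppose $Z(k,j)=X(k,j,-k)$ has, in probability, an asymptotic slope $(A',B)\in(0,\infty)^2$. Then $X-X(0)$ has law $\mathsf M_\theta^{e_4}$ for some $\theta$ satisfying (1.4).*

*Proof.* Choose $\theta_2$, $\theta_4$, and $\theta_1+\theta_3$ with total $\pi$ so that $(\theta_1+\theta_3,\theta_2)=\theta_4(A',B)$. Then split $\theta_1+\theta_3$ so that (1.4) holds. Fix the constant by $Z(3R,0)=\lfloor3RA'\rfloor$. The site used here lies outside both cones of the ball of radius $R$. Apply Proposition 3.4 with $\mathbf w=e_4$ and let $R\to\infty$. ∎

## 4. The case $r>1$

In this section $q=r^{-2}$.

### 4.1. A local lift

Let $Y_0$ be a random plane partition which is $q^{-1}$-Gibbs at all sites of a square $D$. Generate the layers $Y_m(i,j)=X(i,j,m-i-j)$ by the forward rule for $m\ge1$ and by the backward rule for $m\le-1$. Explicitly, with independent geometric variables $\omega$,
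$$Y_m=\min(Y_{m-1}^-+\omega,\ Y_{m-1})\quad(m\ge1),\qquad Y_m=\max(Y_{m+1}^+-\omega,\ Y_{m+1})\quad(m\le-1).\tag{4.1}$$

**Lemma 4.1.** *The backward rule holds at $n$ whenever the cone $n-\mathbb N^3$ meets layer $0$ only inside $D$. The same is true for the forward rule and the cone $n+\mathbb N^3$.*

*Proof.* By reflection it suffices to treat the backward rule. We may assume that $n$ is in a layer $T\ge0$. By (3.3) and the two expressions for $\mathcal E$,
$$q^{-\mathcal E(Y_m)}\prod_{\text{layer }m+1}\kappa\;=\;\prod_vq^{Y_{m+1}(v)-Y_m(v)}(1-q)^{\mathbf 1[Y_{m+1}(v)<Y_m(v)]}\;=\;q^{-\mathcal E(Y_{m+1})}\prod_{\text{layer }m}\kappa^*.\tag{4.2}$$
This is an identity of ratios under finite modifications. Both sides impose the same inequalities between the two layers.

Let $\Delta$ be the part of $n-\mathbb N^3$ in the layers $0,\dots,T$. It is finite. The sites of negative layers outside the cone are generated without reference to $\Delta$. So, given $X$ outside the cone, the law of $X|_\Delta$ is proportional to $q^{-\mathcal E(Y_0)}$ times the product of $\kappa$ over the layers $1,\dots,T+1$. By (4.2) it is proportional to $\prod_\Delta\kappa^*$. Summing over the sites other than $n$ leaves $\kappa^*(n)$. ∎

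### 4.2. Proof of Theorem 1.3, part 1

Condition on the boundary values, and normalize them to be within $o(R_N)$ of $sx_1+tx_2$. For small $c$, formula (2.1) defines $Y_0$ on a square of radius $cR_N$ for every height function with these boundary values. Extend $Y_0$ to $\mathbb Z^2$ by its value at the nearest point of this square. It is Gibbs in the interior of the square, and by (V) it is there within $o(R_N)$ of $Ai+Bj$.

Construct $X$ by (4.1), and let $\eta_N$ be the corresponding configuration. By Lemma 4.1, it satisfies the two rules as required in Proposition 3.4, on a ball of radius $c'R_N$.

A field with law $\mathsf M_\theta^{e_4}$ is also generated from its layer $0$ by (4.1), and that layer has slope $(A,B)$. Use the same variables $\omega$ for both fields. The maps (4.1) have range one and do not increase uniform distances. So the two fields differ by $o(R_N)$ on the ball, and by (3.5) the flatness hypothesis of Proposition 3.4 holds.

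Finally, the vector $\mathbf w$ of (3.6) satisfies
$$\mathbf w=(e_4-e_1)+(-e_2)+2e_3\in\Pi_{14}.$$
Proposition 3.4 gives $\eta_N(k_N\mathbf w+\cdot)\to\mathsf M_\theta^{\mathbf w}$, where $k_N=h_N(0)$ with high probability. Restricting to $\Pi_{123}$ gives $h_N-h_N(0)\to\mu_{s,t}$. ∎

In particular, for $r>1$ every Gibbs measure with asymptotic slope $(s,t)$ equals $\mu_{s,t}$, whether or not it is assumed translation invariant.

## 5. The case $r<1$

Now $q=r^2$. Fix an ergodic Gibbs measure of liquid slope, and let $Y_0$ be the corresponding plane partition modulo constants (Section 2.1). Its slope $(A,B)$ satisfies
$$AB<q(1+A)(1+B).\tag{5.1}$$
The cones meet $\Pi_3$ in infinite sets, so the proof of Lemma 4.1 is not available. We replace it by a free energy argument in the spirit of [Hol71].

### 5.1. Minimizers of the free energy

Put $\lambda=\log(1/q)$ and $\tau=\tau_q$. Let $\nu$ be a translation invariant law of $\nabla Y$ with finite mean. Write $\mathsf h(\nu)$ for its entropy per site, and set
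$$e(\nu)=\mathbb E[Y(0)-Y^-(0)]=\mathbb E[Y^+(0)-Y(0)],\qquad f(\nu)=\lambda e(\nu)-\mathsf h(\nu).$$
The two expectations agree by (2.2). The functional $f$ commutes with ergodic decomposition. It is lower semicontinuous on sets of laws with bounded mean increments. For ergodic $\nu$,
$$f(\nu)\ge\tau(\text{slope of }\nu).\tag{5.2}$$

To see this, take an $N\times N$ square. Its boundary increments have entropy $O(N)$. The conditional entropy of the interior is at most $\mathbb E[\lambda\mathcal E+\log\mathcal Z]$, where $\mathcal Z$ is the partition function. Counting row by row bounds $N^{-2}\log\mathcal Z$ above by a uniformly integrable variable. So (V) gives (5.2) for positive slopes. The same argument works for $q=1$.

A single configuration shows that $\tau(A',B')\le\lambda\min(A',B')$. This gives (5.2) when one slope vanishes, since then $f=0$. By convexity, it also shows that $\tau$ is nonincreasing in each variable.

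Let $\mathcal K$ be the set of invariant laws with mean increments at most $(A,B)$ and with $f\le\tau(A,B)$. It is compact and convex.

**Lemma 5.1.** *Almost all ergodic components of a law in $\mathcal K$ have slope $(A,B)$. For each $w\in\mathbb N^2$,*
$$\sup_{\mathcal K}\ \mathbb E\bigl|Y(kw)-Y(0)-k(Aw_1+Bw_2)\bigr|=o(k).\tag{5.3}$$

*Proof.* Let $\ell$ be the supporting affine function of $\tau$ at $(A,B)$. It is nonincreasing, and it touches $\tau$ only at that point. Averaging over the slopes of the components gives
$$\tau(A,B)\ge f\ge\mathbb E\,\tau\ge\mathbb E\,\ell\ge\tau(A,B).$$
This proves the first claim.

Hence the mean increments are constant on $\mathcal K$, and the expectation in (5.3) is continuous on $\mathcal K$. After division by $k$ it decreases to $0$ along powers of two. Dini's theorem and subadditivity give (5.3). ∎

### 5.2. Adding a layer

**Lemma 5.2.** *Let $Y$ have ergodic increments with slope $(A,B)$, and let $\omega$ be an independent geometric field as in (3.2). The equation*
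$$Y'=\min\bigl((Y')^-+\omega,\ Y\bigr)$$
*has a finite, translation equivariant solution in which $Y'(v)$ depends on $\omega$ only through its values on $v-\mathbb N^2$. This solution has ergodic increments with slope $(A,B)$. The gap $Y(0)-Y'(0)$ is tight uniformly over such laws in $\mathcal K$.*

*Proof.* Start the recursion with $Y'=Y$ on the line $v_1+v_2=-N$. The resulting solutions decrease in $N$, and we let $Y'$ be their limit.

The time constant of last passage percolation with weights $\omega$ in direction $(a,b)$ is $(q(a+b)+2\sqrt{qab})/(1-q)$ [Joh00]. With $A_0=q/(1-q)$, condition (5.1) reads $(A-A_0)(B-A_0)<q/(1-q)^2$. Therefore the time constant exceeds $Aa+Bb$ in some direction. Choose $w\in\mathbb N^2$ so that the passage times $G_k$ from $-(k-1)w$ to $-kw$, with the last site omitted, have mean greater than $Aw_1+Bw_2$.

Iterating the recursion along the concatenated optimal paths gives
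$$Y(0)-Y'(0)\le\sup_{k\ge0}\bigl[Y(0)-Y(-(k+1)w)-G_1-\dots-G_k\bigr].$$
The right side is finite by the ergodic theorem. For uniform tightness, apply the maximal ergodic inequality to the increments of $Y$ over blocks of a fixed large length, and use (5.3).

The field $Y-Y'$ is finite and stationary, so the two slopes agree. Ergodicity holds because $\nabla Y'$ is a factor of $(\nabla Y,\omega)$. ∎

Use Lemma 5.2 to construct $Y_1,Y_2,\dots$ from $Y_0$. Use its reflection, with independent variables, to construct $Y_{-1},Y_{-2},\dots$. Put $X(i,j,m)=Y_m(i,j)$. By construction, the forward rule holds for $m\ge1$ and the backward rule holds for $m\le-1$.

### 5.3. Reversing the construction

**Proposition 5.3.** *The field $X$ satisfies both rules everywhere, and every layer has its law in $\mathcal K$.*

*Proof.* Let $e(m)$ be the value of $e$ for $Y_m$. For $n$ in layer $m$, put $c_m=\mathbb E[-\log\kappa(n)]$ and $c_m^*=\mathbb E[-\log\kappa^*(n)]$. By (3.3),
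$$c_{m-1}^*-c_m=\lambda\bigl(e(m-1)-e(m)\bigr).\tag{5.4}$$
Fix $T\ge1$ and consider the box $[0,N+1]^2\times[-T,T]$. Let $H_N$ be the entropy of $X$ on $[1,N]^2\times[-T,T-1]$, given $X$ on the top and sides of the box. All fields are taken modulo one common constant. We bound $H_N$ in two ways.

*Upper bound.* Order the slab $\mathbb Z^2\times[-T,T-1]$ by decreasing $i+j+m$, breaking ties by $m$ and then by $i$. Fix a site $n$ of the slab. Let $\mathcal A$ be a finite set of earlier sites and sites of layer $T$, containing $n+e_1,n+e_2,n+e_3$. Let $\delta\ge0$ be the mean relative entropy of the law of $X(n)$ given $X|_{\mathcal A}$ with respect to $\kappa^*$. The chain rule gives
$$H_N\le N^2\Bigl(\sum_{m=-T}^{T-1}c_m^*-\delta\Bigr)+O(N).$$

*Lower bound.* Let $\Gamma$ record the differences $Y_m-Y_0$ at $(0,0)$ for $0<m\le T$, and at $(N+1,N+1)$ for $-T\le m<0$. It is tight as $N\to\infty$, and it is determined by the sides of the box. Let $\xi$ be the gradient of $Y_0$ in the box.

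By the Gibbs property, $-\log\mathbb P(\xi)\ge\lambda\mathcal E+\log\mathcal Z$. The right side divided by $N^2$ tends to $\lambda e(0)-\tau(A,B)$ in probability. Also $\mathbb P(\xi\mid\Gamma)\le\mathbb P(\xi)/\mathbb P(\Gamma)$, and $-\log\mathbb P(\Gamma)$ is tight. Fatou's lemma gives
$$H(\xi\mid\Gamma)\ge N^2\bigl(\lambda e(0)-\tau(A,B)\bigr)-o(N^2).$$

After $\Gamma$ and $\xi$, reveal the positive layers in order of increasing $i+j+m$, and then the negative layers in the opposite order. At each site over $[1,N]^2$, the variable $\omega$ is independent of everything revealed earlier. So the site contributes $c_m$ if $m>0$, and $c_m^*$ if $m<0$. Given $\Gamma$, the top and sides have entropy at most $N^2\mathsf h(Y_T)+o(N^2)$. Subtracting this, we obtain
$$H_N\ge N^2\Bigl(\lambda e(0)-\tau(A,B)+\sum_{m=1}^Tc_m+\sum_{m=-T}^{-1}c_m^*-\mathsf h(Y_T)\Bigr)-o(N^2).$$

*Conclusion.* By (5.4), the two bounds give $f(Y_T)+\delta\le\tau(A,B)$. So the law of $Y_T$ is in $\mathcal K$, and $\delta=0$ by (5.2). Thus $X(n)$ has law $\kappa^*$ given layer $T$ and all earlier sites.

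Let $n'\notin n-\mathbb N^3$ be a later site. Only finitely many sites of $n'+\mathbb N^3$ in the slab are not earlier than $n$, and $n$ is not among them. These sites are generated by the kernels $\kappa^*$ without reference to $X(n)$. So we may condition on any finite set of such $n'$ as well. Letting $T\to\infty$ gives the backward rule. Reflection gives the remaining claims. ∎

### 5.4. The slope of the lozenge section

To apply Corollary 3.5 we must control the distances between layers. So far we know only that they are tight.

Put $\phi(M)=-\tau_1(M,B)$. This function is nonnegative and strictly concave, hence strictly increasing. Since $\Lambda(x)=x(1-\log2x)+O(x^3)$,
$$\phi(\infty)=(1+B)\log(1+B)-B\log B.$$
This is the entropy of a geometric variable with mean $B$.

**Lemma 5.4.** *Let $Z(k,j)$ be a $1$-Gibbs plane partition modulo constants. Assume it is invariant under shifts of $j$, and that $\sup_k\mathbb E|Z(k,j)-Z(k,0)-Bj|=o(j)$. Suppose that the following hold along a sequence $K\to\infty$:*

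- *the field of row increments $Z(k,j+1)-Z(k,j)$, seen from a uniformly random row in $[0,K]$, converges to a law with entropy per site $\mathsf h_\infty$;*
- *$(Z(K,0)-Z(0,0))/K$ converges in law to $\bar A\in[0,\infty]$.*

*Then $\mathbb E\,\phi(\bar A)\le\mathsf h_\infty$.*

*Proof.* Fix $L$, and let $\mathcal Z$ count the fillings of $[0,K]\times[0,LK]$ with the boundary values of $Z$. Then $\mathbb E\log\mathcal Z$ is the conditional entropy of the interior. It is at most the entropy of the row increments in the rectangle. By subadditivity and concavity of entropy, $\mathbb E\log\mathcal Z\le LK^2(\mathsf h_\infty+o(1))$.

Write $z_k=Z(k,0)$. With high probability, the rows $0$ and $K$ and all but $o(K)$ other rows are within $o(K)$ of $z_k+Bj$. Call these rows *good*. Fix $M,\varepsilon>0$, and suppose in addition that $z_K-z_0\ge(M+2\varepsilon)K$. We claim that
$$\log\mathcal Z\ge LK^2\phi(M)-CK^2-o(K^2),\tag{5.5}$$
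where $C$ does not depend on $L$.

By (V), there are $\exp(LK^2\phi(M)-o(K^2))$ plane partitions $U$ on the rectangle within $o(K)$ of $Mk+Bj$. Let $\tilde z_k$ be the integer part of the point of $[z_0+\varepsilon K,\ z_K-(M+\varepsilon)K]$ nearest to $z_k$. Then $U(k,j)+\tilde z_k$ is a plane partition. Truncate it below by $\max(Z(0,j),Z(k,0))$ and above by $\min(Z(K,j),Z(k,LK))$. The result is an admissible filling.

The bounds $Z(0,j)$ and $Z(K,j)$ are never active. In a good row, the other two bounds are active only within $C'K$ of the ends of the row, with $C'$ independent of $L$. A piece of a row of $U$ of length $\ell$ has at most $2^{(1+B)\ell+o(K)}$ possible values. So each filling arises from at most $\exp(CK^2+o(K^2))$ choices of $U$. This proves (5.5).

Apply (5.5) for finitely many values of $M$. Let $K\to\infty$, then $L\to\infty$, and finally refine the set of values and let $\varepsilon\to0$. ∎

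**Proposition 5.5.** *The field $X-X(0)$ has law $\mathsf M_\theta^{e_4}$, with $\theta$ given by (1.3). Consequently, the Gibbs measure we started from is $\mu_{s,t}$.*

*Proof.* By Proposition 5.3 and Lemma 5.2, the laws of the translates of $X$, modulo constants, are tight. Let $Q$ be a subsequential limit of their averages over the layers $-K,\dots,0$. It is invariant under $\mathbb Z^3$, it satisfies both rules, and its layers have law in $\mathcal K$.

Up to null sets, invariant events are measurable outside any cone. So the ergodic components of $Q$ also satisfy both rules. By Lemma 5.1, a component has mean gradient $(A,B,-C')$ for some $C'\in[0,\infty]$. Its section $Z(k,j)=X(k,j,-k)$ is $1$-Gibbs by Proposition 3.2.

Suppose $C'=\infty$. Lemma 5.4, applied to this component, gives $\mathsf h_\infty\ge\phi(\infty)$. This forces the row increments to be independent geometric variables. Then $Z(1,j)-Z(0,j)$ is a nondegenerate symmetric random walk which stays nonnegative, and that is impossible.

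So $C'<\infty$, and by Corollary 3.5 the component is $\mathsf M_\theta^{e_4}$ for some $\theta$. By (3.5), $\theta_1/\theta_4=A$ and $\theta_2/\theta_4=B$. Since (1.2) has only one solution, $\theta$ is given by (1.3). Hence $Q=\mathsf M_\theta^{e_4}$. Put $A'=(\theta_1+\theta_3)/\theta_4$.

Now let $Z$ be the section of the original field $X$, and let $\bar A$ be a subsequential limit in law of $(Z(K,0)-Z(0,0))/K$. Fix $\varepsilon>0$ and a large $\ell$. Convergence to $Q$ shows that $Z(k+\ell,0)-Z(k,0)\ge(A'-\varepsilon)\ell$ for all but a small expected fraction of $k\in[0,K]$. Since increments are nonnegative, $\bar A\ge A'$ almost surely.

On the other hand, Lemma 5.4 applies by (5.3). Together with (5.2) for $q=1$, it gives $\mathbb E\,\phi(\bar A)\le\phi(A')$. Therefore $\bar A=A'$ almost surely.

Reflection gives the same conclusion for negative $K$. By (5.3) and monotonicity, $Z$ has asymptotic slope $(A',B)$ in probability. Corollary 3.5 identifies the law of $X$, with the same $\theta$ as above. Restricting to $\Pi_3$ identifies the law of $Y_0$. ∎

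## 6. Consequences

### 6.1. End of the proofs of Theorems 1.2 and 1.3

By Section 4.2 and Proposition 5.5, every ergodic Gibbs measure of slope $(s,t)$ equals $\mu_{s,t}$. The ergodic components of $\mu_{s,t}$ are Gibbs and have this slope, so $\mu_{s,t}$ is itself ergodic.

Consider a subsequential limit of the torus measures, or of the averaged measures in part 2 of Theorem 1.3. It is a translation invariant Gibbs measure with mean slope $(s,t)$. By (V) and subadditivity of entropy, its specific free energy is at most $\sigma_{r^2}(s,t)$.

The free energy of each ergodic component is at least the surface tension of its own slope. The supporting plane of $\sigma_{r^2}$ at $(s,t)$ touches it nowhere else. Hence almost all components have slope $(s,t)$, and the limit is $\mu_{s,t}$. ∎

### 6.2. Bulk limit of Grothendieck random partitions

Let $\ell_i=\lambda_i+N-i$, where $\lambda$ is now the Grothendieck random partition of [GP23] with homogeneous parameters and $\beta<0$. Let $(\xi,\tau)$, with $0<\tau<1$, be a point of its limit curve in the liquid region of the ambient Schur process. Let $z_c$ be the corresponding critical point [GP23, Section 5].

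Choose positive angles with sum $\pi$ such that $\theta_2=\arg(z_c-\beta)$ and $\theta_2+\theta_3=\arg z_c$. Through (1.4) and (1.3), they determine $r>1$ and $(s,t)$.

**Corollary 6.1.** *The point process $\{\ell_i-\lfloor\xi N\rfloor\}$ converges to $\{x:h(0,-x)>h(0,-x-1)\}$, where $h$ has law $\mu_{s,t}$.*

*Proof.* By [GP23, Section 3.3], $(\ell_i)$ has the law of $(x_i^i)$, where $x_i^m$ are the particles of the Schur process. The function $\eta(m,i,x)=\mathbf 1[x_i^m\ge x]$ is a surface with axes $(0,1,-1)$, $(-1,0,1)$, and $(1,0,0)$. It is $1$-Gibbs in the bulk. Identify these axes with those of $\Pi_{14}$, in this order.

The limit shape theorem and gradient formula of [GP23, Section 5.1] give the flatness needed in Proposition 2.1 on a mesoscopic ball, with the slope (3.5). The plane $m=i$ becomes $\Pi_{14}\cap\Pi_{123}$. Its vectors $(1,1,0)$ and $(0,0,1)$ become $\mathbf w$ and $e_3-e_2$. Proposition 2.1 therefore shows that the increments of $x\mapsto\#\{i:\ell_i\ge\lfloor\xi N\rfloor+x\}$ converge to those of $x\mapsto h(0,-x)$. ∎

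## References

[Agg22] A. Aggarwal, *Nonexistence and uniqueness for pure states of ferroelectric six-vertex models*, Proc. Lond. Math. Soc. 124 (2022).

[Agg23] A. Aggarwal, *Universality for lozenge tiling local statistics*, Ann. of Math. 198 (2023).

[BF14] A. Borodin and P. L. Ferrari, *Anisotropic growth of random surfaces in 2+1 dimensions*, Comm. Math. Phys. 325 (2014).

[CKP01] H. Cohn, R. Kenyon, and J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001).

[CMMOP26] F. Colomo, M. Mannatzu, A. Maroncelli, S. Oukassi, and A. G. Pronko, *Boundary correlation functions of the five-vertex model*, arXiv:2612.03577.

[CT21] S. Chhita and F. L. Toninelli, *The domino shuffling algorithm and Anisotropic KPZ stochastic growth*, Ann. H. Lebesgue 4 (2021).

[dGKW21] J. de Gier, R. Kenyon, and S. S. Watson, *Limit shapes for the asymmetric five vertex model*, Comm. Math. Phys. 385 (2021).

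[dGKWZ26] J. de Gier, R. Kenyon, M. Wheeler, and Y. Zhou, *The five vertex model on a rectangle*, arXiv:2606.22004.

[DKLM26] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, and I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.

[EKLP92] N. Elkies, G. Kuperberg, M. Larsen, and J. Propp, *Alternating-sign matrices and domino tilings*, J. Algebraic Combin. 1 (1992).

[GK25] V. Gorin and S. Korotkikh, *On the Martin boundary for discrete TASEP*, arXiv:2510.23430.

[GMT20] A. Giuliani, V. Mastropietro, and F. L. Toninelli, *Non-integrable dimers: universal fluctuations of tilted height profiles*, Comm. Math. Phys. 377 (2020).

[GP23] S. Gavrilova and L. Petrov, *Tilted biorthogonal ensembles, Grothendieck random partitions, and determinantal tests*, arXiv:2305.17747.

[Hol71] R. Holley, *Free energy in a Markovian model of a lattice spin system*, Comm. Math. Phys. 23 (1971).

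[Joh00] K. Johansson, *Shape fluctuations and random matrices*, Comm. Math. Phys. 209 (2000).

[JPS98] W. Jockusch, J. Propp, and P. Shor, *Random domino tilings and the arctic circle theorem*, arXiv:math/9801068.

[Ken] R. Kenyon, *On the 5-vertex model*, lecture at IPAM.

[Ken97] R. Kenyon, *Local statistics of lattice dimers*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997).

[KOS06] R. Kenyon, A. Okounkov, and S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).

[KP22] R. Kenyon and I. Prause, *The genus-zero five-vertex model*, Probab. Math. Phys. 3 (2022).

[LT20] P. Lammers and M. Tassy, *Macroscopic behavior of Lipschitz random surfaces*, arXiv:2004.15025.

[Nor10] E. Nordenstam, *On the shuffling algorithm for domino tilings*, Electron. J. Probab. 15 (2010).

[Pro03] J. Propp, *Generalized domino-shuffling*, Theoret. Comput. Sci. 303 (2003).

[She05] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).

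[WW09] J. Warren and P. Windridge, *Some examples of dynamics for Gelfand–Tsetlin patterns*, Electron. J. Probab. 14 (2009).
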